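\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsfonts,url}

\newcommand{\tpoint}[1]{\vspace{3mm}\par\noindent\refstepcounter{subsection}{\bf\thesubsection.} {\em #1. ---} }
\newcommand{\epoint}[1]{\vspace{3mm}\par\noindent\refstepcounter{subsection}{\thesubsection.} {\em #1.} }
\newcommand{\bpoint}[1]{\vspace{3mm}\par\noindent\refstepcounter{subsection}{\bf\thesubsection.} {\bf #1.} }
\newcommand{\bpf}{\par\medskip\noindent{\em Proof. }}
\newcommand{\epf}{\qed\par\vspace{8pt}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_2}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\khat}{\widehat{k}}
\newcommand{\Kur}{K^{\mathrm{ur}}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\ord}{\operatorname{ord}}
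\newcommand{\cores}{\operatorname{cor}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}

\title[The Massey vanishing conjecture modulo $2$]{Logarithmic forms and the failure of the Massey vanishing conjecture modulo $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a field. The Massey vanishing conjecture at the prime $2$ says that a Massey product of elements of $H^1(F,\Z/2)$ contains $0$ whenever it is defined. It is known for products of order $3$ and $4$, and for number fields. We show that it is false: over some finitely generated extension of $\Qbar$ there is a product of order $6$ or $7$ which is defined and does not contain $0$. The proof specializes unipotent Galois representations of a henselian field to matrices of logarithmic differential forms on its imperfect residue field of characteristic $2$.
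\end{abstract}

\maketitle

\section{Introduction}

The Massey vanishing conjecture of Min\'a\v{c} and T\^an \cite{MT1,MT2} asserts that for any field $F$, any prime $p$ and any $n\geq 3$, a Massey product $\langle\chi_1,\ldots,\chi_n\rangle$ of elements of $H^1(F,\Z/p)$ vanishes, i.e.\ contains $0$, as soon as it is defined. By a theorem of Dwyer \cite{Dwyer}, this is a statement about the central extension
\[
1\longrightarrow \Z/p\longrightarrow U_{n+1}\longrightarrow \overline{U}_{n+1}\longrightarrow 1,
\]
where $U_{n+1}$ is the group of upper triangular unipotent matrices of size $n+1$ over $\F_p$, and $\overline{U}_{n+1}$ is obtained by forgetting the upper right corner. Namely, if $n$ characters of the absolute Galois group $G_F$ form the superdiagonal of a homomorphism to $\overline{U}_{n+1}$, then they should form the superdiagonal of a homomorphism to $U_{n+1}$. The second homomorphism need not lift the first. A counterexample must therefore control every choice of the remaining matrix entries.

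Early vanishing theorems for higher Massey products in Galois cohomology are due to Sharifi \cite{Sharifi} and to Wickelgren \cite{Wickelgren}. The latter obtains the vanishing of products formed from the Kummer classes of $x$ and $1-x$ from Ellenberg's nilpotent obstructions to sections of the fundamental group of $\mathbb{P}^1-\{0,1,\infty\}$. Hopkins and Wickelgren \cite{HopW} then proved that defined triple products modulo $2$ vanish over global fields, and this led to the conjecture. It is now known for $n=3$ \cite{MT1,Matzri,EM,MT2}, for number fields by Harpaz and Wittenberg \cite{HarW}, and for $n=4$ and $p=2$ by Merkurjev and Scavia \cite{MS2}. Further cases are listed in the introduction of \cite{PQ}. The negative results in the literature concern stronger statements: Galois cochains need not be formal \cite{Positselski}, and a fourfold product need not be defined when the consecutive cup products are zero (\cite[Example A.15]{GMT}, \cite{MS1,MS3}).

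This paper shows that the conjecture is false for $p=2$. We construct a field $F$, finitely generated over $\Qbar$, over which a Massey product of one of the two shapes
\begin{equation}\label{twoproducts}
\langle\chi_1,b,a,a',b',\chi_2\rangle,\qquad \langle\chi_3,\chi_1,b,a,a',b',\chi_2\rangle
\end{equation}
is defined and does not vanish (Theorem \ref{main} and Corollary \ref{fg}).

The example is first built over a henselian field $K$ of characteristic $0$ whose residue field $k$ is imperfect of characteristic $2$. The classes $b$ and $b'$ are Kummer classes of units, and the other classes in (\ref{twoproducts}) are unramified. A unipotent representation of $G_K$ with such a superdiagonal specializes to a collection of row vectors and column vectors, each consisting of three logarithmic $1$-forms, such that the wedge product of any row with any column is zero. The four classes $b,a,a',b'$ give one row and one column. Each class added on the left gives another row, and each class added on the right gives another column.

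Section \ref{char2} studies these rows and columns. It shows that three rows and two columns can only occur if the first row and the first column lie in the plane spanned by $db$ and $db'$ (Proposition \ref{threebytwo}). It then gives explicit $b,a,a',b'$ for which they never lie in this plane (Proposition \ref{noplanar}). So the second product in (\ref{twoproducts}) cannot vanish. Section \ref{application} shows that $\langle b,a,a',b'\rangle$ is defined, hence vanishes by \cite{MS2}, and that a representation with a single column can be given one more row after a harmless extension of $k$ (Proposition \ref{extension}). Adding a row and a column separately shows that the first product in (\ref{twoproducts}) is defined. If it vanishes, then adding another row shows that the second is defined.

The specialization rests on the computation by Kato \cite{Kato} and Bloch--Kato \cite{BK} of Galois cohomology in terms of differential forms. Using forms in characteristic $p$ to obstruct statements in characteristic $0$ is an idea familiar from the work of Koll\'ar \cite{Kollar} and Bloch--Esnault \cite{BE}. Subsections \ref{notation}, \ref{logforms} and \ref{massey}--\ref{blochkato} recall standard facts.

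\section{Unipotent representations and logarithmic forms in characteristic $2$}\label{char2}

\bpoint{Notation}\label{notation}
From now on $U_{n+1}$ has entries in $\F_2$, and a character is a continuous homomorphism to $\F_2$. The {\em word} of a continuous homomorphism $\rho:G\to U_{n+1}$ is the sequence of characters $(\rho_{12},\ldots,\rho_{n,n+1})$, and these characters are its {\em letters}. For a field $k$ of characteristic $2$, let $\wp(x)=x^2+x$, and let $[A]$ denote the Artin--Schreier character of $A\in k$.

Let $W=\F_2^3$, with basis $e_1,e_2,e_3$, and let $G$ act on $W$ through a homomorphism to $U_3$ whose two letters are nonzero. The fixed vectors of $W$ are the multiples of $e_1$, and those of $W^*$ are the multiples of $e_3^*$. Since $G$ acts through a $2$-group, every nonzero submodule of $W$ contains $e_1$, and every nonzero submodule of $W^*$ contains $e_3^*$. The same holds after extending scalars to $\F_8$.

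For a field $L$ of characteristic $2$ and $h\in L^3$, let $h^{(2)}$ be the vector obtained by squaring the coordinates of $h$. Call a subspace of $L^3$ {\em rational} if it is spanned by vectors in $\F_2^3$. A basis in reduced echelon form shows that a subspace is rational if and only if it is stable under $h\mapsto h^{(2)}$. We write $h\cdot w$ for the pairing between $W^*\otimes L$ and $W\otimes L$.

\bpoint{Logarithmic forms}\label{logforms}
Let $L$ be a separably closed field of characteristic $2$ with $[L:L^2]$ finite, and let $\Omega=\Omega^1_{L/\F_2}$. A form is {\em logarithmic} if it equals $\dlog t=dt/t$ for some $t\in L^*$. The Cartier operator $C$ is the additive map from closed $1$-forms to $1$-forms with $C(g^2\omega)=gC(\omega)$, $C(dg)=0$ and $C(\dlog t)=\dlog t$.

If $D$ is a derivation of $L$, then so is $D^2$, and differentiating $Dt/t$ gives
\begin{equation}\label{logidentity}
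\omega(D)^2=D(\omega(D))+\omega(D^2)
\end{equation}
for any logarithmic $\omega$. Let $\omega$ and $\omega'$ be triples of logarithmic forms, and suppose that $\omega'(D)=m\,\omega(D)$ for some $m\in L$. Applying (\ref{logidentity}) to both triples gives
\begin{equation}\label{eigenidentity}
(m^2+m)\,\omega(D)^{(2)}=D(m)\,\omega(D)+(\omega'+m\omega)(D^2).
\end{equation}

Call $t_1,\ldots,t_r\in L^*$ {\em independent} if the forms $\dlog t_i$ are linearly independent, or equivalently if the $t_i$ are part of a $2$-basis. For $v\in\F_2^r$, let $t^v$ be the product of those $t_i$ with $v_i=1$. We will use Cartan's lemma: if $\delta_1,\ldots,\delta_r$ are linearly independent $1$-forms and $\sum\beta_i\wedge\delta_i=0$, then $\beta_i=\sum_jM_{ij}\delta_j$ for a symmetric matrix $M$.

\tpoint{Lemma}\label{structure}{\em Let $t_1,t_2,t_3$ be independent, let $\delta_i=\dlog t_i$, and let $v$ range over the nonzero elements of $\F_2^3$.
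\begin{enumerate}
\item[(a)] If $\sum g_i\delta_i$ is closed, then $g_i=\gamma_i^2+\sum_v v_i\kappa_v^2t^v$ for some $\gamma_i,\kappa_v\in L$.
\item[(b)] If $\beta_1,\beta_2,\beta_3$ are logarithmic and $\sum\beta_i\wedge\delta_i=0$, then there are $\lambda_v,\kappa_v\in L$ such that
\[
\beta_i=\sum_v v_i\lambda_v\dlog t^v,\qquad \lambda_v=\lambda_v^2+\kappa_v^2t^v.
\]
Moreover $\lambda_v\dlog t^v=\dlog(p_v^2+q_v^2t^v)$ for some $p_v,q_v\in L$.
\end{enumerate}}

\bpf
Extend the $t_i$ to a $2$-basis. The de Rham complex is the direct sum over the square-free monomials $t^I$ of the complexes spanned over $L^2$ by $t^I$ times products of the $\dlog t_j$. On the summand indexed by $I$, the differential is multiplication by $\dlog t^I$. So a closed $1$-form is an $L^2$-linear combination of the $\dlog t_j$ and the $t^I\dlog t^I$. This gives (a).

For (b), write $\beta_i=\sum_jM_{ij}\delta_j$ with $M$ symmetric. By (a), we have $M_{ij}=\gamma_{ij}^2+\sum_vv_j\kappa_{i,v}^2t^v$. Symmetry gives $v_j\kappa_{i,v}=v_i\kappa_{j,v}$, so $\kappa_{i,v}=v_i\kappa_v$ for some $\kappa_v$. Since $C\beta_i=\beta_i$, we have $\gamma_{ij}=M_{ij}$. Choose $\lambda_v$ with $\wp(\lambda_v)=\kappa_v^2t^v$. Then the symmetric matrix with entries $M_{ij}+\sum_v\lambda_vv_iv_j$ has its entries in $\F_2$. It is therefore a sum of matrices $(v_iv_j)$, and it becomes $0$ after adding $1$ to some of the $\lambda_v$.

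The last claim is clear if $\lambda_v=1$. Otherwise $d\lambda_v=(\lambda_v+\lambda_v^2)\dlog t^v$ gives $\lambda_v\dlog t^v=\dlog(1+\lambda_v)$, and $1+\lambda_v=(1+\lambda_v)^2+\kappa_v^2t^v$.
\epf

\bpoint{Rows and columns}\label{rows}
Let $k$ be a field containing $\Fbar$ with $[k:k^2]$ finite, let $L$ be its separable closure, and let $G=\Gal(L/k)$ act on $W$ as in \ref{notation}. Then $G$ acts diagonally on $W^*\otimes\Omega$ and $W\otimes\Omega$.

\epoint{Definition}\label{pairdef}
A {\em row} is an element $\beta=(\beta_1,\beta_2,\beta_3)$ of $W^*\otimes\Omega$ with logarithmic entries. A {\em column} is an element $\delta=(\delta_1,\delta_2,\delta_3)$ of $W\otimes\Omega$ with logarithmic entries. They are {\em orthogonal} if $\sum\beta_i\wedge\delta_i=0$. A {\em pair} $(\beta,\delta)$ consists of a $G$-invariant row and a $G$-invariant column which are orthogonal, and for which $\beta_1$ and $\delta_3$ are linearly independent over $L$. A pair is {\em planar} if its six entries lie in $L\beta_1+L\delta_3$.

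\tpoint{Lemma}\label{rank}{\em If a pair $(\beta,\delta)$ is not planar, then the entries of $\beta$ and the entries of $\delta$ are two bases of the same three-dimensional subspace of $\Omega$.}

\bpf
Let $\cS$ be the span of the $\delta_i$, and suppose that $r=\dim\cS\leq 2$. The space
\[
H=\Big\{h\in W^*\otimes L:\ \sum h_i\delta_i=0\Big\}
\]
is $G$-stable of dimension $3-r>0$. It does not contain $e_3^*$, so it is not rational. Hence the subspace $H'=\{h\in H: h^{(2)}\in H\}$ has dimension at most $2-r$.

Let $D$ be a derivation annihilated by $\cS$. By (\ref{logidentity}), $D^2$ is also annihilated by $\cS$. Contracting $\sum\beta_i\wedge\delta_i=0$ with $D$ and with $D^2$ shows that $\beta(D)$ and $\beta(D^2)$ lie in $H$. For $h\in H$, contracting $\sum dh_i\wedge\delta_i=0$ with $D$ shows that $D(h)\in H$. So (\ref{logidentity}) gives $\beta(D)\in H'$. As this holds for all such $D$, the $\beta_i$ span a subspace of $\Omega/\cS$ of dimension at most $2-r$, and the pair is planar.

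Thus the $\delta_i$ are linearly independent. By symmetry so are the $\beta_i$, and the two spans agree by Cartan's lemma.
\epf

\tpoint{Proposition}\label{threebytwo}{\em Let $(\beta,\delta)$ be a pair. Suppose that there are rows $\beta',\beta''$, a column $\delta'$, and nonzero characters $\chi_1,\chi_2,\chi_3$ of $G$ such that each of $\beta,\beta',\beta''$ is orthogonal to each of $\delta,\delta'$, and
\[
g\beta'=\beta'+\chi_1(g)\beta,\qquad g\delta'=\delta'+\chi_2(g)\delta,\qquad g\beta''\in\beta''+\chi_3(g)\beta'+\F_2\beta
\]
for all $g\in G$. Then $(\beta,\delta)$ is planar.}

\bpf
Suppose not. Nonzero characters remain nonzero on a Sylow pro-$2$ subgroup, so we may assume that $G$ is a pro-$2$ group. Let $\cS\subset\Omega$ be the three-dimensional space of Lemma \ref{rank}, and let $\cT$ be its dual, which is a quotient of the space of derivations of $L$. By Cartan's lemma, the entries of all the given rows and columns lie in $\cS$. So the rows are linear maps $\cT\to W^*\otimes L$ and the columns are linear maps $\cT\to W\otimes L$. The maps $\beta$ and $\delta$ are $G$-equivariant isomorphisms. Define endomorphisms $T,T',S$ of $\cT$ by
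\[
\beta'=\beta T,\qquad \beta''=\beta T',\qquad \delta'=\delta S.
\]
The orthogonality relations say that the nondegenerate form $(\xi,\eta)=\beta(\xi)\cdot\delta(\eta)$ is symmetric, that $T$, $T'$ and $S$ are self-adjoint, and that $T$ and $T'$ commute with $S$. Also
\begin{equation}\label{galoisTS}
gTg^{-1}=T+\chi_1(g),\qquad gSg^{-1}=S+\chi_2(g).
\end{equation}

{\em Step 1: the minimal polynomials of $T$ and $S$ have degree $3$.} By symmetry it is enough to treat $T$. If the claim fails, then $T+\tau$ has rank at most $1$ for some $\tau\in L$. This $\tau$ is unique, so $g\tau=\tau+\chi_1(g)$ by (\ref{galoisTS}), and $\tau^2+\tau\neq0$. Let $H=\beta(\ker(T+\tau))$. For a derivation $D$ with $h=\beta(D)\in H$, equation (\ref{eigenidentity}) gives
\begin{equation}\label{step1}
(\tau^2+\tau)h^{(2)}=D(\tau)h+(\beta'+\tau\beta)(D^2).
\end{equation}
We claim that the last term is always $0$. Then every line in $H$ is rational, which is absurd because $\dim H\geq2$.

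The claim is clear if $T=\tau$. Otherwise $H$ is a plane, with basis $h_1,h_2$ say, and the image of $\beta'+\tau\beta$ is a line $Lf$. By (\ref{step1}), $\det(h^{(2)},h,f)=0$ for all $h\in H$. Substituting $h=s_1h_1+s_2h_2$ and comparing coefficients of $s_i^2s_j$ gives $\det(h_i^{(2)},h_j,f)=0$ for all $i,j$. If $f\notin H$, this puts the two linearly independent vectors $h_i^{(2)}$ in $Lf$, which is impossible. So $f\in H$, and then $h_i^{(2)}\in H$. Thus $H$ is rational, and $\ker(T+\tau)$ is the kernel of a logarithmic form. By (\ref{logidentity}), this kernel contains the image of $D^2$ whenever it contains the image of $D$. This proves the claim.

{\em Step 2: the elements $1,T,T'$ are a basis of the algebra $\cA=L[S]=L[T]$.} By Step 1, the centralizer of $S$ is the three-dimensional algebra $L[S]$, and it equals $L[T]$. It contains $T'$. Suppose that $\beta''=c_0\beta+c_1\beta'$ with $c_0,c_1\in L$. Then
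\[
dc_0\wedge\beta_i+dc_1\wedge\beta_i'=0\qquad (i=1,2,3).
\]
So $dc_0\wedge dc_1\wedge\beta_i=0$ for three linearly independent $\beta_i$, whence $dc_0\wedge dc_1=0$. If $dc_1\neq0$, write $dc_0=\tau\,dc_1$. Then all the $\beta_i'+\tau\beta_i$ are multiples of $dc_1$, contrary to Step 1. So $dc_1=0$, and then $dc_0=0$. Thus $c_0$ and $c_1$ are squares, and applying $C$ gives $\beta''=\sqrt{c_0}\,\beta+\sqrt{c_1}\,\beta'$. Hence $c_0,c_1\in\F_2$. But then $g\beta''\in\beta''+\F_2\beta$ for all $g$, contradicting $\chi_3\neq0$.

{\em Step 3: every eigenvalue of $S$ in $L$ is simple.} Suppose that $\tau\in L$ is a multiple root of the characteristic polynomial. By Step 1, its eigenspace is a line spanned by a vector of the form $\xi=(S+\tau)\xi'$. This line is $G$-stable by (\ref{galoisTS}), because a cubic has only one multiple root. We have $(\xi,\xi)=(\xi',(S+\tau)\xi)=0$. Put $w=\delta(\xi)$, and write $\beta$ as in Lemma \ref{structure}(b). Then
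\[
0=(\xi,\xi)=\sum_v\lambda_v\,(v\cdot w)^2=\sum_v(\lambda_v^2+\kappa_v^2t^v)(v\cdot w)^2.
\]
Since $1$ and the $t^v$ are linearly independent over $L^2$, we get $\kappa_v=0$, and so $\lambda_v\in\F_2$, whenever $v\cdot w\neq0$. The set of $v\in W^*$ with $v\cdot w=0$ is a proper submodule, so it is annihilated by $e_1$. Therefore $\lambda_v\in\F_2$ whenever $v_1=1$. It follows that $\beta_1=\sum_i u_i\delta_i$ for some $u\in W^*$. As $\beta_1$ is $G$-invariant, so is $u$. Hence $\beta_1\in\F_2\delta_3$, which contradicts the definition of a pair.

{\em Step 4: the eigenlines of $S$.} A cubic polynomial over $L$ has a root in $L$, so $S$ has one or three eigenlines. These are permuted by the pro-$2$ group $G$, so at least one is $G$-stable. Let $L\xi$ be any $G$-stable eigenline, and let $m:\cA\to L$ give the action of $\cA$ on it. By Step 3 there is an orthogonal decomposition $\cT=L\xi\oplus\cT'$, stable under $\cA$ and $G$, and the ideal $\ker m$ contains the projection onto $\cT'$. Each of $T+m(T)$ and $S+m(S)$ generates this ideal, so both are invertible on $\cT'$. By (\ref{galoisTS}), neither $m(T)$ nor $m(S)$ lies in $\F_2$.

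Put $f=\beta(\xi)$ and $w=\delta(\xi)$, so $f\cdot w\neq0$. Choose a derivation $D$ with image $\xi$. Let $\eta$, $\eta_1$ and $\eta_2$ be the components in $\cT'$ of the image of $D^2$, of $\beta^{-1}(f^{(2)})$ and of $\delta^{-1}(w^{(2)})$, respectively. Equation (\ref{eigenidentity}) gives
\begin{align*}
(T+m(T))\,\eta&=\wp(m(T))\,\eta_1,\\
(T'+m(T'))\,\eta&=\wp(m(T'))\,\eta_1,\\
(S+m(S))\,\eta&=\wp(m(S))\,\eta_2.
\end{align*}
If $\eta=0$, then $\eta_1=\eta_2=0$, so the $G$-stable lines $Lf$ and $Lw$ are rational. They are then $Le_3^*$ and $Le_1$, contradicting $f\cdot w\neq0$. So $\eta$, $\eta_1$ and $\eta_2$ are all nonzero. By Step 2, $\ker m$ is spanned by $T+m(T)$ and $T'+m(T')$. Hence $\cA\eta=(\ker m)\eta=L\eta_1$. So $L\eta=L\eta_1=L\eta_2$ is a second eigenline of $S$. It is $G$-stable, because $L\eta_1$ depends only on the line $L\xi$.

Therefore $S$ has three eigenlines $L\xi_1,L\xi_2,L\xi_3$, all of them are $G$-stable, and the preceding argument applies to each. Put $f_i=\beta(\xi_i)$ and $w_i=\delta(\xi_i)$. For each $i$ we obtain an index $j(i)\neq i$ such that
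\begin{equation}\label{pattern}
f_i^{(2)}\in Lf_i+L^*f_{j(i)},\qquad w_i^{(2)}\in Lw_i+L^*w_{j(i)}.
\end{equation}

{\em Step 5: the contradiction.} We have $f_i\cdot w_l\neq0$ if and only if $i=l$. Thus for $i\neq l$,
\begin{equation}\label{orth}
f_i^{(2)}\cdot w_l^{(2)}=(f_i\cdot w_l)^2=0.
\end{equation}
By (\ref{pattern}), this rules out $j(i)=j(l)$. So $j$ is a permutation without fixed points, i.e.\ a $3$-cycle. Taking $l=j(i)$ in (\ref{orth}) now shows that the coefficient of $w_l$ in $w_l^{(2)}$ is zero. So squaring permutes the three lines $Lw_l$ cyclically, and each of them is spanned by a vector of $W\otimes\F_8$. They are $G$-stable and $\F_8\subset k$, so all three equal $Le_1$. This is absurd.
\epf

\bpoint{Artin--Schreier coordinates}\label{AS}
Suppose that the word of $\rho:G\to U_3$ is $([A],[A'])$. For $P\in k$, choose $\theta,\theta',\zeta\in L$ with $\wp(\theta)=A$, $\wp(\theta')=A'$ and $\wp(\zeta)=P+A\theta'$, and put $Q=P+AA'$,
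\[
\Theta=\begin{pmatrix}1&\theta&\zeta\\0&1&\theta'\\0&0&1\end{pmatrix},\quad
\Phi=\begin{pmatrix}1&A&P\\0&1&A'\\0&0&1\end{pmatrix},\quad
\Phi^{-1}=\begin{pmatrix}1&A&Q\\0&1&A'\\0&0&1\end{pmatrix}.
\]
The entrywise square of $\Theta$ is $\Theta^{(2)}=\Phi\Theta$. So $g\mapsto\Theta^{-1}g(\Theta)$ is a homomorphism $G\to U_3$ with word $([A],[A'])$. Adding $c$ to $P$ adds $[c]$ to its corner entry. Hence this homomorphism equals $\rho$ for a suitable $P$, which we may change by any element of $\wp(k)$. The action on $\zeta$ and on $\zeta+\theta\theta'$ shows that
\begin{equation}\label{corner}
\rho_{13}=[P+A\theta']\ \text{ over }k(\theta'),\qquad \rho_{13}=[Q+A'\theta]\ \text{ over }k(\theta).
\end{equation}

Let $\beta$ be an invariant row and $\delta$ an invariant column for $\rho$. Then $\phi=\beta(\Theta^{(2)})^{-1}$ and $\psi=\Theta^{(2)}\delta$ are triples of closed forms defined over $k$, with $\phi_1=\beta_1$ and $\psi_3=\delta_3$. We have $C\phi=\beta\Theta^{-1}=\phi\Phi$ and $C\psi=\Theta\delta=\Phi^{-1}\psi$. Explicitly,
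\begin{equation}\label{cartiereq}
\begin{aligned}
C\phi_2&=\phi_2+A\phi_1, &\qquad C\phi_3&=\phi_3+A'\phi_2+P\phi_1,\\
C\psi_2&=\psi_2+A'\psi_3, & C\psi_1&=\psi_1+A\psi_2+Q\psi_3,
\end{aligned}
\end{equation}
and
\begin{equation}\label{wedge}
\sum\beta_i\wedge\delta_i=\phi_1\wedge C\psi_1+C\phi_2\wedge C\psi_2+C\phi_3\wedge\psi_3.
\end{equation}

\bpoint{Four classes which admit no planar pair}\label{example}
Let $k_0$ be the rational function field $\Fbar(x,y,z,\pi)$, and put
\begin{gather*}
\mu=\frac{x}{\pi^4},\qquad \mu'=\frac{y}{\pi^4},\qquad B=\pi^6z,\qquad B'=\frac{\pi^6(xy+z)}{1+\pi^4x^2y^2z},\\
b=1+B,\qquad b'=1+B',\qquad a=[\mu^2b],\qquad a'=[\mu'^2b'].
\end{gather*}
The element $B'$ is chosen so that $(\mu\mu')^2BB'+\pi^{-14}(B+B')=\mu\mu'$. With $\nu=\mu\mu'+\pi^{-7}$, this says that
\begin{equation}\label{relation}
(\mu\mu')^2bb'+\nu^2(b+b')=\wp(\mu\mu').
\end{equation}

For $d\geq0$, regard $k_0$ as a subfield of the Laurent series field
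\[
\khat_d=\Fbar(x,y,z,s_1,\ldots,s_d)((\pi)).
\]
Let $\ord$ be the $\pi$-adic valuation. Extend it to differential forms by taking the least valuation of a coefficient with respect to $dx,dy,dz,ds_i,\dlog\pi$. Expanding in the $2$-basis $x,y,z,s_i,\pi$ shows that $\ord d\omega\geq\ord\omega$, and that $\ord C\omega\geq\frac12\ord\omega$ for a closed $1$-form $\omega$. The leading terms of $\dlog b$ and $\dlog b'$ are $\pi^6dz$ and $\pi^6d(xy+z)$, so $b$ and $b'$ are independent in $\khat_d$. The characters $a$ and $a'$ are also represented by $\mu+\mu^2B$ and $\mu'+\mu'^2B'$. These have valuation $-4$ and their leading terms are not squares, so $a$ and $a'$ are nonzero over $\khat_d$.

\tpoint{Proposition}\label{noplanar}{\em Let $k=\khat_d$, and let $G$ act on $W$ through any homomorphism with word $(a,a')$. Then there is no planar pair $(\beta,\delta)$ with $\beta_1=\dlog b$ and $\delta_3=\dlog b'$.}

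\bpf
Suppose that there is one. Use \ref{AS} with $A=\mu+\mu^2B$ and $A'=\mu'+\mu'^2B'$. After changing $P$ by an element of $\wp(k)$, we may assume that either $\ord P\geq-8$ or the leading term of $P$ is not a square. Put $r=\min(\ord P,-8)$. Then $\ord Q\geq r$.

Let $\partial=x\,\partial/\partial x+y\,\partial/\partial y$. This derivation kills $xy$, $z$ and $\pi$, and hence $b$ and $b'$. It satisfies $\partial^2=\partial$, $\partial A=\partial\mu=\mu$ and $\partial A'=\partial\mu'=\mu'$. Let it act on forms by the Lie derivative, which does not decrease $\ord$. The forms $\phi_i$ and $\psi_i$ are closed and lie in the span of $db$ and $db'$, so $\partial$ kills them. Applying $\partial$ to (\ref{cartiereq}) gives
\begin{equation}\label{flat}
\partial(C\phi_3)=\mu'\phi_2+(\partial P)\phi_1,\qquad \partial(C\psi_1)=\mu\psi_2+(\partial Q)\psi_3.
\end{equation}

Let $c=\ord C\phi_3$. By (\ref{flat}), $\ord(A'\phi_2)=\ord(\mu'\phi_2)\geq\min(c,r+6)$. By (\ref{cartiereq}), the same bound holds for $\ord\phi_3$. Thus $c\geq\frac12\min(c,r+6)$. Since $r+6<0$, this forces $c\geq\frac12(r+6)$. The same argument applies to $\psi$, so
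\begin{equation}\label{small}
\ord C\phi_3,\ \ord C\psi_1\ \geq\ \tfrac12(r+6)\ >\ r+6.
\end{equation}

We next show that $r=-8$. Otherwise $r=\ord P<-8$. Let $\pi^rP_0$ be the leading term of $P$. Since it is not a square, $dP$ and $dQ$ have the same leading term $\pi^r\omega$, where $\omega=dP_0+rP_0\dlog\pi\neq0$. Differentiating (\ref{cartiereq}) gives
\[
dP\wedge\phi_1\wedge dA'=d(C\phi_3)\wedge dA',\qquad dQ\wedge\psi_3\wedge dA=d(C\psi_1)\wedge dA.
\]
By (\ref{small}), the right hand sides have valuation greater than $r+2$. The coefficients of $\pi^{r+2}$ on the left are therefore zero:
\[
\omega\wedge dz\wedge dy=0,\qquad \omega\wedge d(xy+z)\wedge dx=0.
\]
Hence $\omega=h\,(dz+x\,dy)$ with $h\neq0$, and $\omega\wedge d\omega=h^2\,dx\wedge dy\wedge dz\neq0$. But $\omega$ has no $\dlog\pi$ term, so $\omega=dP_0$ is closed. This is a contradiction.

So $r=-8$, and $C\phi_3$ and $C\psi_1$ have valuation at least $-1$. Let $R=\partial P+\mu'A=\partial Q+\mu A'$. We have $\ord R\geq-8$ and $\partial R+R=\mu\mu'$, so $\ord R=-8$. By (\ref{cartiereq}) and (\ref{flat}),
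\[
\mu'\,C\phi_2=R\phi_1+\partial(C\phi_3),\qquad \mu\,C\psi_2=R\psi_3+\partial(C\psi_1).
\]
The forms $R\phi_1$ and $R\psi_3$ have valuation $-2$ and linearly independent leading terms. So $\ord(\mu\mu'\,C\phi_2\wedge C\psi_2)=-4$, i.e.\ $\ord(C\phi_2\wedge C\psi_2)=4$. The other two terms on the right of (\ref{wedge}) have valuation at least $5$. Thus $\beta$ and $\delta$ are not orthogonal.
\epf

\section{Application to Massey products in Galois cohomology}\label{application}

\bpoint{Massey products}\label{massey}
Cohomology has coefficients in $\F_2$ unless others are indicated. For a field $F$ of characteristic $0$, write $(f)\in H^1(F)$ for the Kummer class of $f\in F^*$, and $(f,t)=(f)\cup(t)$. The entries of a homomorphism $\rho:G_F\to U_{n+1}$ are cochains satisfying
\begin{equation}\label{coboundary}
d\rho_{ij}=\sum_{i<l<j}\rho_{il}\cup\rho_{lj}.
\end{equation}
By \cite{Dwyer}, $\langle\chi_1,\ldots,\chi_n\rangle$ vanishes if and only if there is a homomorphism with word $(\chi_1,\ldots,\chi_n)$. It is defined if and only if there are homomorphisms with words $(\chi_1,\ldots,\chi_{n-1})$ and $(\chi_2,\ldots,\chi_n)$ which induce the same homomorphism with word $(\chi_2,\ldots,\chi_{n-1})$.

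Let $V$ be the module defined by $\rho$, and let $N\subset V^*$ be the annihilator of the first basis vector. Let $\mathfrak{r}(\rho)\in H^1(F,N)$ be the class of the extension $0\to N\to V^*\to\F_2\to0$. Adding a new top row to $\rho$, with first letter $\chi$, amounts to lifting $\chi$ to $H^1(F,V^*)$. This is possible if and only if
\begin{equation}\label{criterion}
\chi\cup\mathfrak{r}(\rho)=0\quad\text{in }H^2(F,N).
\end{equation}
We then say that $\rho$ {\em extends on the left by} $\chi$. The dual representation, with its basis in reverse order, has the reversed word, and extending it on the left amounts to extending $\rho$ on the right.

\bpoint{Lifts to characteristic $0$}\label{lifts}
Let $k$ be a finitely generated extension of $\Fbar$, with separable closure $L$. Choose a Cohen ring $\mathcal{O}$ of $k$. Its fraction field contains the fraction field $E_0$ of the Witt vectors of $\Fbar$. For a finite extension $E$ of $E_0$, the field $K_E=\mathcal{O}[1/2]\otimes_{E_0}E$ is complete and discretely valued with residue field $k$. We call the union $K$ of the $K_E$ a {\em lift} of $k$. It is a henselian field containing $\Qbar$, with residue field $k$ and value group $\Q$. If $k'$ is a finitely generated separable extension of $k$, then $\mathcal{O}$ embeds in a Cohen ring of $k'$, so $K$ is contained in a lift $K'$ of $k'$.

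Let $\Kur$ be the maximal unramified extension of $K$, and let $I=G_{\Kur}$, so that $G_K/I=\Gal(L/k)$. Characters of $\Gal(L/k)$ are identified with unramified characters of $G_K$. Every element of $H^1(\Kur)$ is the class of a unit $f$, and $(f)\mapsto\dlog\bar f$ is a well defined Galois equivariant homomorphism $H^1(\Kur)\to\Omega$. Here the bar denotes the residue.

Let $u$ be a unit in a finite extension of $K$, and let $A$ lie in the residue field of this extension. By Hensel's lemma applied to the norm form of the unramified quadratic algebra defined by $A$,
\begin{equation}\label{normform}
[A]\cup(u)=0\quad\text{if }\ \bar u=X^2+XY+AY^2\text{ for some residues }X,Y.
\end{equation}

\bpoint{Symbols and differential forms}\label{blochkato}
The field $\Kur$ is the union of the fields $K_E^{\mathrm{ur}}$, which are henselian and discretely valued with residue field $L$. Fix one of them, let $\varpi$ be a uniformizer, and let $\varepsilon$ be the valuation of $2$. We use the following part of the description of the filtration on $H^2(K_E^{\mathrm{ur}})$ due to Kato and Bloch--Kato (\cite{Kato}, \cite[Cor.~1.4.1 and \S5]{BK}; see also \cite{Nakamura}). Let $f_i$ and $t_i$ be units such that $\sum(f_i,t_i)=0$.
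\begin{enumerate}
\item[(i)] We have $\sum\dlog\bar f_i\wedge\dlog\bar t_i=0$.
\item[(ii)] If $f_i=1+\varpi^mg_i$ with $g_i$ integral and $0<m<2\varepsilon$, then $\sum\bar g_i\dlog\bar t_i$ is zero when $m$ is odd, and is closed when $m$ is even.
\end{enumerate}
Also, since $L$ is separably closed, every unit congruent to $1$ modulo $\varpi^{2\varepsilon}$ is a square.

\tpoint{Lemma}\label{symbols}{\em Let $t_1,t_2,t_3$ be units of $\Kur$.
\begin{enumerate}
\item[(a)] If $\bar t_1,\bar t_2$ are independent and $(f,t_1)=(f,t_2)=0$ in $H^2(\Kur)$, then $(f)=0$.
\item[(b)] If $\bar t_1,\bar t_2,\bar t_3$ are independent and $\sum(f_i,t_i)=0$ in $H^2(\Kur)$, then $(f_i)=\sum_{v\neq0}v_i\,(n_v)$, where $n_v$ is a norm from $\Kur(\sqrt{t^v})$.
\end{enumerate}}

\bpf
We may assume that $f$ and the $f_i$ are units, and that all the elements and relations are defined over one field $K_E^{\mathrm{ur}}$. We are free to multiply $f$ and the $f_i$ by squares. In (b) we are also free to multiply $(f_1,f_2,f_3)$ by $(n^{v_1},n^{v_2},n^{v_3})$ for a unit $n=p^2-q^2t^v$, because $(n,t^v)=0$. It suffices to show that these operations make $f$ and the $f_i$ congruent to $1$ modulo $\varpi^{2\varepsilon}$.

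Consider (b). By \ref{blochkato}(i) and Lemma \ref{structure}(b), we can arrange that all $\dlog\bar f_i=0$, and then that all $\bar f_i=1$. Suppose that $f_i=1+\varpi^mg_i$ with $0<m<2\varepsilon$. If $m$ is odd, then all $\bar g_i=0$ by \ref{blochkato}(ii). If $m$ is even, write $\bar g_i$ as in Lemma \ref{structure}(a), lift the $\gamma_i$ and $\kappa_v$, and multiply $f_i$ by
\[
(1+\varpi^{m/2}\gamma_i)^2\prod_v(1-\varpi^m\kappa_v^2t^v)^{v_i}.
\]
Since $\varepsilon+m/2>m$, in both cases the $f_i$ are now congruent to $1$ modulo $\varpi^{m+1}$.

The same induction proves (a). First $d\bar f\wedge d\bar t_i=0$ for $i=1,2$, so $\bar f$ is a square. If $f=1+\varpi^mg$, then $\bar g=0$ for $m$ odd. For $m$ even, $d\bar g\wedge d\bar t_i=0$ for $i=1,2$, so $\bar g$ is a square.
\epf

\epoint{Remark} For two symbols, the conclusion of Lemma \ref{symbols}(b) holds over any field of characteristic not $2$, by the common slot lemma. Decompositions of this kind for longer relations appear in Merkurjev's proof of the norm residue theorem in degree two \cite{Merkurjev}.

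\bpoint{The rows and columns of a Galois representation}\label{admissible}
Keep the notation of \ref{example}. Call a finitely generated extension $k$ of $k_0$ {\em admissible} if it embeds over $k_0$ in some $\khat_d$. Over an admissible field, $a$ and $a'$ are nonzero, and $b$ and $b'$ are independent. Fix a lift $K_0$ of $k_0$ and units of $K_0$ with residues $b$ and $b'$. In a word or a Massey product, $b$ and $b'$ will denote the Kummer classes of these units. All lifts below contain $K_0$.

\tpoint{Lemma}\label{fourfold}{\em The Massey product $\langle b,a,a',b'\rangle$ vanishes over $K_0$.}

\bpf
Merkurjev and Scavia prove that over any field a fourfold Massey product modulo $2$ vanishes if it is defined \cite[Thm.~1.2]{MS2}. So it suffices to find $\rho$ with word $(a,a')$ which extends on the left by $b$ and on the right by $b'$. Let $\rho$ be the unramified homomorphism given by \ref{AS} with $A=\mu^2b$, $A'=\mu'^2b'$ and $P=AA'+\nu^2b$. Then $Q=\nu^2b$, and using (\ref{relation}) for the second equation,
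\[
P+A\theta'=b\,(\mu\theta'+\nu)^2,\qquad Q+A'\theta=b'(\mu'\theta+\nu)^2+\wp(\mu\mu').
\]
For this $\rho$, the module $N$ of \ref{massey} is induced from $\ker a'$, and Shapiro's isomorphism takes $\mathfrak{r}(\rho)$ to the restriction of $\rho_{13}$. By (\ref{corner}), this restriction is $[b(\mu\theta'+\nu)^2]$. Its cup product with $b$ is zero by (\ref{normform}), taking $X=0$. So $\rho$ extends on the left by $b$. The same argument, applied to the dual and to $\ker a$, shows that $\rho$ extends on the right by $b'$.
\epf

\epoint{Construction}\label{construction}
Let $K$ be a lift of an admissible field $k$. Let $\rho$ be a unipotent representation of $G_K$ whose word is $(b,a,a',b')$, preceded by at most two unramified letters and followed by at most one. Write it in block form
\[
\rho=\begin{pmatrix}\rho_{V_1}&\mathbf{B}&*\\0&\rho_W&\mathbf{D}\\0&0&\rho_{V_2}\end{pmatrix},
\]
where $\rho_W$ has word $(a,a')$. Thus $\dim V_1\leq3$, $\dim W=3$ and $\dim V_2\leq2$. The lower left entries of $\mathbf{B}$ and $\mathbf{D}$ are $b$ and $b'$.

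Suppose that the three diagonal blocks are trivial on $I$. Then $\mathbf{B}$ and $\mathbf{D}$ restrict to homomorphisms on $I$, and define $\Gal(L/k)$-invariant elements of
\[
H^1(\Kur)\otimes\Hom(W,V_1)\qquad\text{and}\qquad H^1(\Kur)\otimes\Hom(V_2,W).
\]
Their matrix product is zero in $H^2(\Kur)\otimes\Hom(V_2,V_1)$ by (\ref{coboundary}). Apply the map $H^1(\Kur)\to\Omega$. The rows of $\mathbf{B}$, read from the bottom, become rows $\beta,\beta',\ldots$ in the sense of \ref{pairdef}. The columns of $\mathbf{D}$, read from the left, become columns $\delta,\ldots$. By \ref{blochkato}(i), each of these rows is orthogonal to each of these columns. Since $\beta_1=\dlog b$ and $\delta_3=\dlog b'$, we see that $(\beta,\delta)$ is a pair. If the word is $(\chi_3,\chi_1,b,a,a',b',\chi_2)$, then the invariance of $\mathbf{B}$ and $\mathbf{D}$ gives the three transformation rules in Proposition \ref{threebytwo}.

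\tpoint{Lemma}\label{unramified}{\em For every $\rho$ as in \ref{construction}, the three diagonal blocks are trivial on $I$, and the pair $(\beta,\delta)$ is not planar. In particular, each of $\beta$ and $\delta$ has linearly independent entries.}

\bpf
The block $\rho_{V_2}$ has no off-diagonal entry other than an unramified letter. The corner entry of $\rho_W$ restricts to a character $(f)$ of $I$, and (\ref{coboundary}) gives $b\cup(f)=(f)\cup b'=0$ in $H^2(\Kur)$. So $\rho_W$ is trivial on $I$ by Lemma \ref{symbols}(a).

Now \ref{construction} applies to the subquotient of $\rho$ with word $(b,a,a',b')$, and produces the pair $(\beta,\delta)$. If it were planar, an embedding of $k$ in $\khat_d$ would give a planar pair over $\khat_d$, contradicting Proposition \ref{noplanar}. The last assertion of the lemma then follows from Lemma \ref{rank}.

There remains $\rho_{V_1}$ when $\dim V_1=3$. Its corner entry restricts to a character of $I$. By (\ref{coboundary}) for the top row of $\mathbf{B}$, the cup product of this character with each entry of the bottom row of $\mathbf{B}$ is zero in $H^2(\Kur)$. Since $\beta_1$ and $\beta_2$ are linearly independent, the character is zero by Lemma \ref{symbols}(a).
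\epf

\tpoint{Corollary}\label{seven}{\em Let $K$ be a lift of an admissible field, and let $\chi_1,\chi_2,\chi_3$ be nonzero unramified characters of $G_K$. Then $\langle\chi_3,\chi_1,b,a,a',b',\chi_2\rangle$ does not vanish over $K$.}

\bpf
A homomorphism with this word would give a pair which is planar by Proposition \ref{threebytwo} and not planar by Lemma \ref{unramified}.
\epf

\bpoint{Adding a letter}
To use Corollary \ref{seven}, we need long Massey products which are defined. They come from the next result. Recall that a field extension is {\em regular} if it is separable and the smaller field is algebraically closed in the larger. Nonzero characters stay nonzero in such an extension.

\tpoint{Proposition}\label{extension}{\em Let $K$, $k$ and $\rho$ be as in \ref{construction}, with $\dim V_2=1$. There are an admissible regular extension $k'$ of $k$, a lift $K'\supset K$ of $k'$, and a nonzero unramified character $\chi$ of $G_{K'}$, such that the restriction of $\rho$ to $G_{K'}$ extends on the left by $\chi$. If the word of $\rho$ is $(b,a,a',b')$, the same holds with ``right'' in place of ``left''.}

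\bpf
Choose units $t_1,t_2,t_3$ of $\Kur$ whose classes are the restrictions to $I$ of the entries of $\mathbf{D}$. We will use only that the diagonal blocks are trivial on $I$ and that the $\bar t_i$ are independent. By Lemma \ref{unramified}, this holds for $\rho$, and also for the dual of $\rho$ when the word is $(b,a,a',b')$. So it suffices to extend on the left.

We first write $\mathfrak{r}=\mathfrak{r}(\rho)\in H^1(K,N)$ as a sum of corestrictions over an unramified extension. Let $N_0\subset N$ be the annihilator of $V_1$. Since $I$ acts trivially on $V_1$, the restriction of $\mathfrak{r}$ to $I$ comes from a class $\mathfrak{r}_0\in H^1(\Kur,N_0)$. There is an exact sequence
\[
0\longrightarrow\F_2\longrightarrow N_0\longrightarrow W^*\longrightarrow0,
\]
whose boundary map sends $v\in W^*=H^0(\Kur,W^*)$ to $(t^v)$. So the image $((f_1),(f_2),(f_3))$ of $\mathfrak{r}_0$ in $H^1(\Kur,W^*)$ satisfies $\sum(f_i,t_i)=0$. Take $n_v$ as in Lemma \ref{symbols}(b), and let $u_v\in\Kur(\sqrt{t^v})$ have norm $n_v$. For $v\neq0$, choose a lift $\tilde v\in N_0$ of $v$. It is invariant over $\Kur(\sqrt{t^v})$. The classes $\mathfrak{r}_0$ and $\sum_{v\neq0}\cores((u_v)\otimes\tilde v)$ have the same image in $H^1(\Kur,W^*)$. Their difference is therefore $(u_0)\otimes\tilde0$, where $u_0\in\Kur$ and $\tilde0$ denotes the nonzero element of $\F_2\subset N_0$. As the value group is divisible, we may take all the $u_v$ to be units. Hence there is a finite unramified extension $K_l$ of $K$, with residue field $l$, over which all these data are defined and
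\begin{equation}\label{corsum}
\mathfrak{r}=\sum_{v\in\F_2^3}\cores_{K_l(\sqrt{t^v})/K_l}\big((u_v)\otimes\tilde v\big)\quad\text{in }H^1(K_l,N).
\end{equation}
The residue field of $K_l(\sqrt{t^v})$ is $l_v=l(\sqrt{\bar t^{\,v}})$.

Let $\mathbb{A}$ be the affine space over $k$ attached to the $k$-vector space $l$. Let $Z$ be the affine $k$-scheme whose points in a $k$-algebra $\Lambda$ are the solutions of
\[
X_v^2+X_vY_v+AY_v^2=\bar u_v\quad(v\in\F_2^3),\qquad A\in l\otimes_k\Lambda,\quad X_v,Y_v\in l_v\otimes_k\Lambda.
\]
The map $A:Z\to\mathbb{A}$ is smooth by the Jacobian criterion, because $X_v$ and $Y_v$ generate the unit ideal. Over a geometric point of $\mathbb{A}$, the form $X^2+XY+AY^2$ is a product of two independent linear forms. So the fiber is a product of unit groups of finite algebras, and is a nonempty open subset of an affine space. Thus $Z$ is smooth and geometrically integral, and its function field $k'$ is regular over both $k$ and $k(\mathbb{A})$.

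The field $k'$ is admissible. Indeed, $Z$ has the $k$-point $A=0$, $X_v=1$, $Y_v=1+\bar u_v$. Choose \'etale coordinates centered at this point, say $e$ in number, and an embedding $k\subset\khat_d$. By the implicit function theorem, for $M$ large there is a $\khat_{d+e}$-point of $Z$ with coordinates $\pi^Ms_{d+1},\ldots,\pi^Ms_{d+e}$. These are algebraically independent over $k$, so this point gives an embedding of $k'$ in $\khat_{d+e}$.

Let $K'\supset K$ be a lift of $k'$, and let $K_l'=K_lK'$. The generic point of $Z$ gives an element $A$ of the residue field $l\otimes_kk'$ of $K'_l$. Put
\[
\chi=\cores_{K_l'/K'}[A]=[\Tr A].
\]
The trace is a nonzero linear form on $\mathbb{A}$, so it does not lie in $\wp(k(\mathbb{A}))$. Hence $\chi\neq0$. By (\ref{normform}) and the equations of $Z$, we have $[A]\cup(u_v)=0$ over $K_l'(\sqrt{t^v})$ for all $v$. The projection formula and (\ref{corsum}) give
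\[
\chi\cup\mathfrak{r}=\cores_{K_l'/K'}([A]\cup\mathfrak{r})=\sum_v\cores_{K_l'(\sqrt{t^v})/K'}\big(([A]\cup(u_v))\otimes\tilde v\big)=0.
\]
This is the criterion (\ref{criterion}).
\epf

\tpoint{Theorem}\label{main}{\em There is a lift $K$ of an admissible field over which, for suitable unramified characters $\chi_i$, one of the Massey products
\[
\langle\chi_1,b,a,a',b',\chi_2\rangle,\qquad\langle\chi_3,\chi_1,b,a,a',b',\chi_2\rangle
\]
is defined and does not vanish. In particular, the Massey vanishing conjecture is false for $p=2$.}

\bpf
By Lemma \ref{fourfold}, there is a homomorphism $\rho:G_{K_0}\to U_5$ with word $(b,a,a',b')$. Apply Proposition \ref{extension} to $\rho$ twice, once on each side. We obtain a lift $K_1$ of an admissible field, and nonzero unramified characters $\chi_1$ and $\chi_2$, such that over $K_1$ the homomorphism $\rho$ extends on the left by $\chi_1$ and also extends on the right by $\chi_2$. So $\langle\chi_1,b,a,a',b',\chi_2\rangle$ is defined over $K_1$. If it does not vanish, we are done.

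Otherwise there is $\sigma:G_{K_1}\to U_7$ with word $(\chi_1,b,a,a',b',\chi_2)$. Deleting the last row and column of $\sigma$ gives a homomorphism $\sigma_0$ with word $(\chi_1,b,a,a',b')$. By Proposition \ref{extension}, there is a lift $K_2\supset K_1$ of an admissible field over which $\sigma_0$ extends on the left by a nonzero unramified character $\chi_3$. This extension and $\sigma$ both induce $\sigma_0$, so $\langle\chi_3,\chi_1,b,a,a',b',\chi_2\rangle$ is defined over $K_2$. The extension of residue fields is regular, so $\chi_1$ and $\chi_2$ are still nonzero. By Corollary \ref{seven}, the product does not vanish.
\epf

\tpoint{Corollary}\label{fg}{\em For some $n\in\{6,7\}$ the following holds. Every algebraically closed field $F_0$ of characteristic $0$ has a finitely generated extension $F$ such that some Massey product of $n$ elements of $H^1(F,\Z/2)$ is defined and does not vanish.}

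\bpf
The field $K$ of Theorem \ref{main} contains $\Qbar$. The homomorphism $G_K\to\overline{U}_{n+1}$ showing that the product is defined descends to a subfield $F$ which is finitely generated over $\Qbar$. The product does not vanish over $F$, since it does not vanish over $K$. This settles the case $F_0=\Qbar$.

In general, take the fraction field of $F\otimes_{\Qbar}F_0$. If the product vanished there, it would vanish over the function field of $Y_F$ for some variety $Y$ over $\Qbar$. A smooth $\Qbar$-point of $Y$ embeds this function field over $F$ in a field of iterated Laurent series $F'=F((y_1))\cdots((y_d))$. The map $G_{F'}\to G_F$ has a section, so the product would vanish over $F$.
\epf

\epoint{Remark} The proof does not decide which of the two alternatives in Theorem \ref{main} occurs, and it says nothing about products of order $5$. Together with \cite{MT1} and \cite{MS2}, it shows that the least order at which the conjecture fails modulo $2$ is $5$, $6$ or $7$.

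\epoint{Remark} The fourfold products in \cite[Example A.15]{GMT} and \cite{MS1,MS3} fail to vanish because they are not defined, so they are consistent with the conjecture. The theorem of Harpaz and Wittenberg \cite{HarW} shows that $F$ in a counterexample cannot be a number field. Our argument needs a residue field with at least three independent differentials (Lemma \ref{rank}), whereas the residue fields of a number field are perfect.

\end{document}
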